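\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\def\ni{\noindent}
\def\bD{\mathbf{D}}\def\bE{\mathbf{E}}\def\bG{\mathbf{G}}\def\bL{\mathbf{L}}
\def\bM{\mathbf{M}}\def\bP{\mathbf{P}}\def\bQ{\mathbf{Q}}\def\bS{\mathbf{S}}
\def\bT{\mathbf{T}}
\def\sG{\mathscr{G}}\def\sK{\mathscr{K}}\def\sP{\mathscr{P}}
\def\sR{\mathscr{R}}\def\sX{\mathscr{X}}
\def\ok{\overline{k}}
\def\ad{\mathrm{ad}}
\def\Lie{\mathrm{Lie}}
\def\kW{{}_kW}
\newcommand{\head}[1]{\vskip5mm\centerline{\bf #1}\vskip3mm}
\newcommand{\pp}{\vskip2mm\noindent}

\begin{document}

\centerline{\bf Tits systems in linear algebraic groups and Zariski density}
\vskip6mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\it Abstract.} Let $\bG$ be a smooth connected affine group over an infinite field $k$. We show that for every irreducible Tits system $(B,N)$ in $\bG(k)$, either $B$ is Zariski-dense modulo the radical, or the system is spherical and $B$ is the group of rational points of a pseudo-parabolic subgroup. We deduce a classification of the weakly-split Tits systems in quasi-reductive groups which needs no assumption on the Weyl group or on the size of the panels, and in which ``nilpotent'' is relaxed to ``virtually solvable''. We also show that the dense case occurs in every possible spherical type. For example, the abstract group $\mathrm{SO}_3(\mathbf{R})$ has a Tits system of type $E_8$.

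\head{1. Introduction}

\ni{\bf 1.1.} Let $k$ be an infinite field, with algebraic closure $\ok$ and separable closure $k_s\subseteq\ok$, and let $\bG$ be a smooth connected affine $k$-group. We follow the terminology of [8] and [15]. Thus $\bG$ is {\it pseudo-reductive} if its $k$-unipotent radical $\sR_{u,k}(\bG)$ is trivial, and {\it quasi-reductive} if its $k$-split unipotent radical $\sR_{us,k}(\bG)$ is trivial. For reductive $\bG$, ``pseudo-parabolic'' means ``parabolic''.

Write $\bG^{\ad}$ for the adjoint group of the maximal reductive quotient of $\bG_{\ok}$, and $\pi:\bG_{\ok}\to\bG^{\ad}$ for the projection. We call a subset of $G:=\bG(k)$ {\it dense in $\bG$} if its image is Zariski-dense in $\bG^{\ad}$. For semi-simple $\bG$ this is ordinary Zariski-density.

Let $G^+$ be generated by the groups $\sR_{us,k}(\bP)(k)$, where $\bP$ runs over the pseudo-parabolic $k$-subgroups. A subgroup $\sG$ of $G$ is {\it admissible} if it contains $G^+$ and is dense in $\bG$. The group $G$ is admissible, and so are all the groups $\sG$ studied in [15] (see 2.3 there).

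\pp{\bf 1.2. Standard Tits systems.} The pseudo-parabolic $k$-subgroups of $\bG$ form a thick spherical building on which $G^+$ acts strongly transitively ([8], C.2). Its Coxeter system $(\kW,R)$ is that of the $k$-root system of $\bG$. An admissible group $\sG$ therefore has a {\it standard} Tits system, unique up to conjugacy, and $\bP\mapsto\sG\cap\bP(k)$ is an order-preserving bijection from the pseudo-parabolic $k$-subgroups onto the parabolic subgroups of this system. The {\it type} of $\bP$ is the corresponding subset $J$ of $R$; the minimal $\bP$ have type $\emptyset$.

We view $R$ as a Coxeter graph. If $J$ is a union of connected components, $\sG$ acts strongly transitively on the factor of the building with graph $R-J$. The stabilizers of a chamber and of an apartment through it form a Tits system, which we call {\it standard of type $J$}.

\pp{\bf 1.3.} Now let $(B,N)$ be any Tits system in an admissible group $\sG$. Put $H=B\cap N$ and $W=N/H$, and let $S$ be the set of distinguished generators of $W$. Neither $W$ nor $S$ is assumed finite. For $X\subseteq S$ put $W_X=\langle X\rangle$ and $\sG_X=BW_XB$.

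The system is {\it saturated} if $H=\bigcap_{n\in N}nBn^{-1}$. It is {\it weakly-split} if $B=HU$ for a nilpotent normal subgroup $U$ of $B$, and {\it split} if it is saturated and one can take $B=H\ltimes U$. When $\bG$ is quasi-reductive, the standard systems of type $J$ are split, with $U=\sR_{us,k}(\bP)(k)$.

We prove three theorems. The first has no hypothesis on the Tits system.

\pp{\bf Theorem A.} {\em Let $(B,N)$ be a Tits system in an admissible subgroup $\sG$ of $\bG(k)$.
\begin{enumerate}
\item[(i)] There is a smallest pseudo-parabolic $k$-subgroup $\bP$ with $B\subseteq\bP(k)$, and $B$ is dense in $\bP$.
\item[(ii)] We have $\sG\cap\bP(k)=\sG_Y$, where $Y$ is a union of connected components of $S$ and $W_{S-Y}$ is finite.
\item[(iii)] Let $J$ be the type of $\bP$. If a connected component $R_0$ of $R$ meets both $J$ and $R-J$, then $R_0$ is of type $A_m$ with $m\geqslant2$, and $R_0-J$ is a single end vertex.
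\end{enumerate}
In particular, if $S$ is connected, then either $B$ is dense in $\bG$, or $W$ is finite and $B=\sG\cap\bP(k)$.}

\vskip2mm
The exceptional components in (iii) do occur: they give the rank one systems coming from the $2$-transitive action on a projective space ([15], 5.3).

\pp{\bf Theorem B.} {\em Let $\bG$ be quasi-reductive, and let $(B,N)$ be a Tits system in an admissible group $\sG$ such that $B=HU$ for a virtually solvable normal subgroup $U$ of $B$. Then $W$ is finite and $B=\sG\cap\bP(k)$, where $\bP$ is a pseudo-parabolic $k$-subgroup whose type $J$ is a union of connected components of $R$. If the system is saturated, it is standard of type $J$.

Hence, if $R$ has $c$ connected components, $\sG$ has exactly $2^c$ conjugacy classes of saturated weakly-split Tits systems, and all of them are split.}

\vskip2mm
One might hope that the dense case of Theorem A never arises for spherical systems of high rank, so that the splitting hypothesis could simply be dropped there. This is false.

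\pp{\bf Theorem C.} {\em Suppose that $k$ has infinite transcendence degree over its prime field (for instance, that $k$ is uncountable). Let $\bG$ be an absolutely almost simple $k$-group, isotropic or not, of absolute type $A$, $D$ or $E$. A finite Coxeter system is that of a Tits system $(B,N)$ in $\bG(k)$ with $B$ Zariski-dense if and only if it has no component of type $H_3$ or $H_4$.}

\vskip2mm
The ``only if'' part holds in any group, by Tits [19]. By Theorem 1 of Caprace and Marquis [7], Tits systems of finite rank in a compact group are spherical. So Theorem C determines all the Coxeter systems of finite rank that occur in $\mathrm{SO}_3(\mathbf{R})$ or in $\mathrm{SU}(n)$, $n\geqslant 2$.

\pp{\it Remark 1.} The closest earlier result is the main theorem of Prasad ([15], Theorem B). It gives $B=\sG\cap\bP(k)$ under three assumptions: $W$ is finite, $U$ is nilpotent, and $B$ has infinite index in $B\cup BsB$ for all $s\in S$. Our Theorem B removes the first and third assumptions and weakens the second. The further condition imposed on $B$ in the second part of Prasad's theorem forces $J=\emptyset$ ([15], Remark 1 and 6.5).

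When $R$ is empty, Theorem B gives $B=\sG$ for every quasi-reductive group. Theorem A of [15] gives this for spherical systems when $\bG$ is reductive or perfect, and gives only $[\sG:B]<\infty$ for a general pseudo-reductive group.

\vskip2mm
These questions go back to Caprace and Marquis [7], who conjectured that anisotropic reductive groups have no nontrivial split spherical Tits systems. Abramenko and Zaremsky [2] proved special cases, and showed that a split system of finite index in a reductive group is trivial; the conjecture was settled in [15]. For abstract groups, weakly-split irreducible spherical systems of rank at least two have Moufang buildings [9]. Non-split systems in free groups appear in [18], 11.14.

From [15] we take the idea of exploiting a dense double coset of the closure of $B$. There the splitting supplies a unipotent subgroup, and through it a pseudo-parabolic subgroup containing $B$. Our Proposition 3 obtains the pseudo-parabolic subgroup from the dense double coset alone, over any field.

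\pp{\it Remark 2.} Quasi-reductivity is needed in Theorem B, as the $2$-transitive group $k\rtimes k^\times$ shows. So is the infinitude of $k$ ([15], Remark 3). We do not know whether Theorem C holds over number fields, or for groups with two root lengths.

\vskip2mm
After the preparations in \S\S2 and 3, Theorems A, B and C are proved in \S\S4, 5 and 6. The last section is independent of the others.

\head{2. Preliminaries}

\ni{\bf 2.1.} We use the following facts from [8], \S\S2.1--2.3, 3.5 and C.2. Let $\bS$ be a maximal $k$-split torus. By a {\it root} we mean a root of $\bG/\sR_{u,k}(\bG)$ relative to $\bS$. The pseudo-parabolic $k$-subgroups containing $\bS$ are the groups $\bP(\lambda):=P_{\bG}(\lambda)\sR_{u,k}(\bG)$, for cocharacters $\lambda$ of $\bS$. One has $\bP(\lambda)\subseteq\bP(\mu)$ exactly when every root $a$ with $\langle a,\lambda\rangle\geqslant0$ has $\langle a,\mu\rangle\geqslant0$.

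Any two pseudo-parabolic $k$-subgroups share a maximal $k$-split torus. The pseudo-parabolic $k$-subgroups of such a subgroup $\bQ$ are those of $\bG$ contained in $\bQ$.

The image $\pi(\bP(\lambda))$ is the parabolic subgroup of $\bG^{\ad}$ defined by $\pi\circ\lambda$, and its unipotent radical is $\pi(U_{\bG}(\lambda))$. Every root has a positive multiple which is a weight of $\bS$ on $\Lie(\bG^{\ad})$.

\pp{\bf 2.2.} Let $\bP=\bP(\lambda)$ and let $\sG$ be admissible. We need three consequences.

\pp(P1) {\it $\bP(k)$ is the inverse image of $\pi(\bP)$ in $G$. In particular, if $\bP\neq\bG$, then $\bP(k)$ is not dense in $\bG$.}

Indeed, the inverse image is $\bQ(k)$ for some $\bQ\supseteq\bP$. If $\bQ\ne\bP$, then $\bQ$ contains the root group of a root $a$ with $\langle a,\lambda\rangle<0$. The $k$-points of this root group are Zariski-dense in it, and its image does not lie in $\pi(\bP)$.

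\pp(P2) {\it At most one double coset of $\sG\cap\bP(k)$ in $\sG$ is dense in $\bG$.}

Let $\bP_0\subseteq\bP$ be minimal. If $w\in\kW$ is not the longest element, some positive root stays positive under $w^{-1}$, so $\pi(\bP_0)w\pi(\bP_0)$ has dimension less than $\dim\bG^{\ad}$. Thus the complement of the big Bruhat cell in $\sG$ is not dense, and a dense double coset must contain the big cell.

\pp(P3) {\it $\sG\cap\bP(k)$ is an admissible subgroup of $\bP(k)$.}

It contains $\bP(k)^+$ by 2.1. The set $U_{\bG}(-\lambda)(k)\cdot(\sG\cap\bP(k))$ contains a translate of the big cell of $\sG$, so it is dense in $\bG$. Multiplication $\pi(U_{\bG}(-\lambda))\times\pi(\bP)\to\bG^{\ad}$ is an open immersion. Hence the image of $\sG\cap\bP(k)$ is Zariski-dense in $\pi(\bP)$, which maps onto $\bP^{\ad}$.

\pp{\bf 2.3.} For Tits systems and buildings we refer to [1] and [5]. The subgroups of $\sG$ containing $B$ are the $\sG_X$, and $(B,N\cap\sG_X)$ is a Tits system in $\sG_X$. One has $BwB\cdot BvB=BwvB$ when lengths add.

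The double cosets of $\sG_X$ correspond to those of $W_X$. Each of the latter has a unique shortest element, which is its only element having no reduced expression that begins or ends in $X$.

If $Y$ is a union of components of $S$ and $Z=S-Y$, the building is the product of the buildings with chamber sets $\sG/\sG_Z$ and $\sG/\sG_Y$. Their graphs are $Y$ and $Z$ respectively.

\pp{\bf Lemma 1.} {\em Let $V$ be a nilpotent normal subgroup of a $2$-transitive permutation group. An element of $V$ with a fixed point is trivial.}

\pp{\it Proof.} If $V\neq1$, its center is a nontrivial normal subgroup, hence transitive. It permutes the fixed points of any element of $V$.\hfill$\square$

\vskip2mm
For Weyl groups the next statement is Lemma 2 of [15], where part of the proof is credited to Stembridge.

\pp{\bf Lemma 2.} {\em Let $(W,S)$ be a Coxeter system, let $s\in S$ lie in a component $S_0$ with $W_{S_0}$ finite, and put $Y=S-\{s\}$. If $W=W_Y\cup W_YsW_Y$, then $S_0$ is of type $A_n$ and $s$ is an end vertex.}

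\pp{\it Proof.} In its reflection representation $\mathbf{R}^n$, the group $W_{S_0}$ is $2$-transitive on the orbit of the fundamental weight $\omega_s$. This orbit is equidistant, spans $\mathbf{R}^n$ and has sum zero, so it is the vertex set of a regular $n$-simplex. Reflections act on it as transpositions. Thus $W_{S_0}$ is the full symmetry group of the simplex, and $\omega_s$ is a vertex of the simplex.\hfill$\square$

\head{3. Four basic propositions}

We say that a closed subgroup $\bD$ of a connected $\ok$-group {\it has a dense double coset} if some $\bD g\bD$ is Zariski-dense. This property passes to the identity component of $\bD$ and to closed overgroups.

The first proposition belongs to the circle of results of Brundan [6] and of Guralnick, Malle and Tiep [11]. We claim no novelty for it, but include a short proof.

\pp{\bf Proposition 1.} {\em A proper connected reductive subgroup $\bD$ of a connected reductive $\ok$-group $\bL$ has no dense double coset.}

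\pp{\it Proof.} Suppose it has one. The variety $\bL/\bD$ is affine and its $\bD$-invariant functions are constant. Invariants separate closed orbits, so the base point is the only closed $\bD$-orbit.

Let $\bT$ be a maximal torus of $\bD$ and $x$ a $\bT$-fixed point of $\bL/\bD$. The orbit of $x$ under a Borel subgroup of $\bD$ containing $\bT$ is an orbit of a unipotent group, hence closed. Therefore $\bD x$ is closed, and $x$ is the base point.

It follows that $N_{\bL}(\bT)(\ok)\subseteq\bD(\ok)$. So $\bT$ is maximal in $\bL$, and the two groups have the same Weyl group. They then have the same number of roots, and $\bD=\bL$.\hfill$\square$

\vskip2mm
Two parabolic subgroups have {\it opposite types} if one is conjugate to an opposite of the other. The two subgroups are allowed to coincide.

\pp{\bf Proposition 2.} {\em Let $k'\subseteq\ok$ be a separably closed field with algebraic closure $\ok$, and let $\bL$ be a simple adjoint $k'$-group. Suppose that a subgroup $D$ of $\bL(k')$ lies in a proper parabolic subgroup of $\bL_{\ok}$, but in no proper parabolic $k'$-subgroup. Then $D$ lies in two proper parabolic subgroups of $\bL_{\ok}$ of opposite types.}

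\pp{\it Proof.} Only the types $A_n$, $D_n$ with $n\geqslant5$ odd, and $E_6$ need attention, since otherwise $-1$ is in the Weyl group.

Let $\bL=\mathrm{PGL}(E)$, and let $A$ be the $k'$-algebra spanned by the inverse image of $D$ in $\mathrm{GL}(E)$. As $E$ is a simple $A$-module, $A$ is a matrix algebra over a purely inseparable extension of $k'$. So $A\otimes\ok$ is a matrix algebra over a local ring, and has only one simple module. The reducible module $E\otimes\ok$ therefore has a simple submodule and a simple quotient of equal dimension. This gives the two parabolic subgroups.

For the other types, let $\bQ$ be minimal among the parabolic subgroups of $\bL_{\ok}$ containing $D$. Let $\bM$ be a Levi factor, and $I\ne\emptyset$ the set of simple roots outside $\bM$. The image $\overline D$ of $D$ in $\bM$ lies in no proper parabolic subgroup of $\bM$. For $i\in I$, let $\bQ_i\supseteq\bQ$ be the corresponding maximal parabolic subgroup. We are done if $I$ meets its image under the opposition involution, so assume that it does not.

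The group $D$ fixes a nonzero vector in $\Lie(\bL)/\Lie(\bQ_i)$. Otherwise $\bQ_i$ would be an isolated reduced point of the fixed-point scheme of $D$ in the flag variety. That scheme is defined over $k'$, so $\bQ_i$ would be defined over $k'$.

Decompose $\Lie(\bL)/\Lie(\bQ_i)$ into weight spaces for the center of $\bM$. The unipotent radical of $\bQ$ strictly raises these weights. Taking a lowest nonzero component of the fixed vector, we see that $\overline D$ fixes a nonzero vector $v$ in one weight space.

Up to a graph automorphism, the possibilities for $I$ are listed below in Bourbaki's numbering, with a choice of $i$. The weight spaces are minuscule modules, given up to duals of the factors, and $E_d$ is the natural module of $\mathrm{SL}_d$.
$$\begin{array}{c|c|c|c|l}
\bL& I&i&\bM&\text{weight spaces}\\ \hline
D_n&\{n\}&n&A_{n-1}&\Lambda^2E_n\\
E_6&\{1\}&1&D_5&\text{half-spin}\\
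E_6&\{3\}&3&A_1A_4&E_2\otimes\Lambda^2E_5,\ \ E_5\\
E_6&\{1,3\}&3&A_4&\Lambda^2E_5,\ \ \Lambda^2E_5,\ \ E_5\\
E_6&\{3,6\}&6&A_1A_3&E_4,\ \ E_2\otimes E_4,\ \ E_4
\end{array}$$
In each case we show that the stabilizer of the line $\ok v$ lies in a proper parabolic subgroup of $\bM$, which is a contradiction.

For $E_d$, for $E_2\otimes E_4$, and for $\Lambda^2E_d$ with $d$ odd, the support of the tensor $v$ is a proper nonzero subspace of the natural module (of $E_4$ in the second case).

A vector in $E_2\otimes\Lambda^2E_5$ determines a subspace $F\subset\Lambda^2E_5$ of dimension one or two. The divided squares of the elements of $F$ span a subspace of $\Lambda^4E_5$ of dimension at most three. If it is nonzero we are done. If it is zero, all elements of $F$ are decomposable, and their supports span a nonzero subspace of $E_5$ of dimension at most four.

Finally, write the half-spin module as $\Lambda^0E_5\oplus\Lambda^2E_5\oplus\Lambda^4E_5$. The unipotent subgroup $\Lambda^2E_5$ moves any vector $(c,\omega,\eta)$ with $c\neq0$ to a vector $(c,0,\eta')$. The closure of the $\mathrm{SL}_5$-orbit of the latter contains the weight vector $(c,0,0)$. Hence every homogeneous $\mathrm{Spin}_{10}$-invariant of positive degree vanishes identically, and $v$ is unstable. Kempf's optimal parabolic subgroup [12] is proper and contains the stabilizer of $\ok v$.\hfill$\square$

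\pp{\bf Proposition 3.} {\em Let $D$ be a subgroup of $\bG(k)$ which is not dense in $\bG$. If the Zariski-closure of $\pi(D)$ has a dense double coset in $\bG^{\ad}$, then $D$ lies in a proper pseudo-parabolic $k$-subgroup.}

\pp{\it Proof.} We may divide by $\sR_{u,k}(\bG)$ and assume that $\bG$ is pseudo-reductive. Let $\bD$ be the identity component of the Zariski-closure of $D$ in $\bG$. It is a smooth $k$-subgroup normalized by $D$, and $\pi(\bD)$ is a proper subgroup of $\bG^{\ad}$ with a dense double coset.

\vskip1mm
{\it Step 1: reduction to $k=k_s$.} In the building of $\bG$ over $k_s$, let $\Omega$ be the convex subcomplex fixed by $\bD(k_s)$. It is stable under $D$ and under $\mathrm{Gal}(k_s/k)$. It contains no pair of opposite vertices, for otherwise $\pi(\bD)$ would lie in a proper Levi subgroup, against Proposition 1.

We now use the center theorem ([14], [13], [16]): a convex subcomplex of a thick spherical building is either a subbuilding, or contains a point fixed by all automorphisms of the building that preserve the subcomplex. So if $\Omega\neq\emptyset$, some proper pseudo-parabolic $k_s$-subgroup is Galois-stable and normalized by $D$. It descends to a pseudo-parabolic $k$-subgroup ([8], 3.5.2), and this contains $D$.

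It remains to rule out $\Omega=\emptyset$. We may thus assume that $k=k_s$ and that $\bD$ lies in no proper pseudo-parabolic $k$-subgroup. Note that $\bD(k)$ is now Zariski-dense in $\bD$.

\vskip1mm
{\it Step 2: $\pi(\bD)$ has no nontrivial character.} By Theorem C.3.8 of [8], a subgroup of $\bG(k)$ normalizing a nontrivial $k$-split smooth connected unipotent subgroup lies in a proper pseudo-parabolic $k$-subgroup. Hence $\bD$ is quasi-reductive. A maximal torus of $\bD$ is then the product of a central torus and a torus of the derived group ([15], 1.3). A cocharacter $\lambda$ of the central torus satisfies $\bD\subseteq P_{\bG}(\lambda)$. So $P_{\bG}(\lambda)=\bG$, and $\pi\circ\lambda$ is trivial. Thus the derived group of $\pi(\bD)$ contains a maximal torus of $\pi(\bD)$, which proves the claim.

\vskip1mm
{\it Step 3: two parabolic subgroups of opposite types.} By Proposition 1, $\pi(\bD)$ is not reductive. By Borel and Tits [4] it lies in a proper parabolic subgroup. So there is a simple factor $\bL$ of $\bG^{\ad}$, with projection $\rho:\bG_{\ok}\to\bL$, such that $\rho(\bD)$ lies in a proper parabolic subgroup of $\bL$. We claim that it lies in two of opposite types. This is clear unless $\bL$ is simply laced of rank at least two, so assume that it is.

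Let $\bT$ be a maximal $k$-torus of $\bG$. It lies in a Levi $k$-subgroup, that is, a $k$-subgroup mapping isomorphically over $\ok$ onto the maximal reductive quotient ([8], 3.4.6). This gives $\bL$ a split $k$-structure, with Chevalley root homomorphisms $x_a$ such that $x_a(k)\subseteq\rho(G)$. Put
$$k'=\{c\in\ok\mid x_a(c)\in\rho(G)\}.$$
This additive group is independent of $a$, because the Weyl group is transitive on the roots. The commutator formula in a subsystem of type $A_2$ shows that it is closed under multiplication. So $k'$ is a field between $k$ and $\ok$.

The group $G$ is generated by $Z_{\bG}(\bT)(k)$ and the $k$-points of the root groups. The latter map into the groups $x_a(k')$. An element of $Z_{\bG}(\bT)(k)$ maps to an element $t$ of $\rho(\bT)$ normalizing every $x_a(k')$. So $a(t)\in k'$ for all $a$, and $t\in\bL(k')$ since $\bL$ is adjoint. We obtain
$$\bL(k')^+\subseteq\rho(G)\subseteq\bL(k').$$
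Consequently every proper parabolic $k'$-subgroup of $\bL$ is $\rho(G)$-conjugate to one containing $\rho(\bT)$. By (P1), its inverse image in $G$ is the group of $k$-points of a proper pseudo-parabolic subgroup. Hence $\rho(\bD(k))$ lies in no proper parabolic $k'$-subgroup, and Proposition 2 proves the claim.

\vskip1mm
{\it Step 4.} Let $\bQ_1$ and $\bQ_2$ be the two parabolic subgroups. Choose a nontrivial simple $\bL$-module $E$ in which $\bQ_1$ stabilizes a line $\ok v$. Then $\bQ_2$ stabilizes a line $\ok f$ in $E^*$. By Step 2, $\rho(\bD)$ fixes both $v$ and $f$. The nonconstant function $g\mapsto f(gv)$ on $\bG^{\ad}$ is then constant on each double coset of $\pi(\bD)$, a contradiction.\hfill$\square$

\pp{\bf Proposition 4.} {\em Let $(B,N)$ be a Tits system in an admissible group $\sG$, and let $B\subseteq D\subseteq\sG$ be a subgroup. Let $D'$ be the Zariski-closure of $\pi(D)$, and write $\sG\cap\pi^{-1}(D')=\sG_X$. Then:
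\begin{enumerate}
\item[(a)] the components of $S$ not contained in $X$ together generate a finite group;
\item[(b)] $D'$ has a dense double coset;
\item[(c)] either $D$ is dense in $\bG$, or it lies in a proper pseudo-parabolic $k$-subgroup.
\end{enumerate}}

\pp{\it Proof.} We first show that an infinite reduced word $s_1s_2\cdots$ has only finitely many letters outside $X$. Put $w_n=s_1\cdots s_n$ and $F_n=\bigcap_{0\leqslant i\leqslant n}w_i\sG_Xw_i^{-1}$. These groups are closed in the noetherian topology that $\sG$ inherits from $\bG^{\ad}$, so their sequence is eventually constant.

The group $B\cap w_nBw_n^{-1}$ fixes the gallery $B,w_1B,\dots,w_nB$, so it lies in $F_n$. It is transitive on the chambers other than $w_nB$ in the $s_{n+1}$-panel of $w_nB$, and there are at least two of them. If $s_{n+1}\notin X$, they have distinct images in $\sG/\sG_X$, so $F_{n+1}\ne F_n$. This proves the assertion.

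A word with distinct letters is reduced, so $S-X$ is finite. Suppose that some $s\in S-X$ lies in a component $S_0$ with $W_{S_0}$ infinite. We construct an infinite reduced word containing $s$ infinitely often.

If some finite connected $T\subseteq S_0$ containing $s$ has $W_T$ infinite, repeat a Coxeter element of $W_T$; its powers are reduced by Speyer's theorem [17]. Otherwise choose finite connected sets $s\in T_1\subsetneq T_2\subsetneq\cdots$, and let $u_i$ be the longest element of $W_{T_i}$. Then $u_{i+1}=u_iv_i$ with lengths adding. The element $v_i^{-1}=u_{i+1}u_i$ sends a positive root with support $T_{i+1}$ to a negative root, so $v_i$ involves $s$. The word $u_1v_1v_2\cdots$ is as required. This contradiction proves (a).

By (a), $\sG$ is a finite union of double cosets of $\sG_X$. One of them is dense, which gives (b). Now (c) follows from Proposition 3.\hfill$\square$

\head{4. Proof of Theorem A}

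\ni{\bf 4.1. Proof of (i).} Choose $\bP$ minimal among the pseudo-parabolic $k$-subgroups containing $B$. By (P3) we may apply Proposition 4(c) to $\bP$, and it shows that $B$ is dense in $\bP$. Let $\bP_1$ be another pseudo-parabolic $k$-subgroup containing $B$. We must show that $\bP\subseteq\bP_1$.

Write $\bP=\bP(\lambda)$ and $\bP_1=\bP(\mu)$, with $\lambda,\mu$ cocharacters of one torus $\bS$. Embed $\bG/\sR_{u,k}(\bG)$ in a general linear group so that $\bS$ is diagonal. The $(i,j)$ entry of the image of an element of $B$ vanishes unless $\lambda_i\geqslant\lambda_j$ and $\mu_i\geqslant\mu_j$. So $B$ lies in $\bP(\nu)$ whenever $\nu=p\lambda+q\mu$ with positive integers $p,q$.

For $p$ much larger than $q$ we have $\bP(\nu)\subseteq\bP$, hence equality. Thus every root orthogonal to $\lambda$ is orthogonal to $\mu$. If $\bP\not\subseteq\bP_1$, there is therefore a root $a$ with $\langle a,\lambda\rangle>0>\langle a,\mu\rangle$. Choose $p,q$ with $\langle a,\nu\rangle=0$, and put $\bQ=\bP(\nu)$.

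The projection to the centralizer of $\nu$ retains only the entries with $\nu_i=\nu_j$. For an element of $B$, such an entry vanishes unless $\lambda_i=\lambda_j$. So the image of $B$ in $\bQ^{\ad}$ centralizes the image of $\lambda$, which is nontrivial because of the root $a$. It thus lies in a proper Levi subgroup of $\bQ^{\ad}$. This contradicts Proposition 1 and Proposition 4(b), applied to $\bQ$.

\pp{\bf 4.2. Proof of (ii).} Write $\sG\cap\bP(k)=\sG_Y$. By (P1) and Proposition 4(a), the components of $S$ not contained in $Y$ generate a finite group. It remains to show that no $s\in S-Y$ is adjacent to a vertex $t\in Y$. Suppose that it is.

We have $\sG_{Y\cup\{s\}}=\sG\cap\bQ(k)$ for some pseudo-parabolic $\bQ\supset\bP$. Replacing $\bG$ by $\bQ$, as (P3) allows, we may assume that $S=Y\cup\{s\}$. Then $\bP$ is a maximal proper pseudo-parabolic $k$-subgroup. Let $S_0$ be the component of $s$, and $w_0$ the longest element of the finite group $W_{S_0}$.

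By (i), a pseudo-parabolic $k$-subgroup containing $B\cup BsB$ contains $\sG_Y$ as well, so it equals $\bG$. By Proposition 4(c), $B\cup BsB$ is dense in $\bG$. Since $B$ is not, $\sG_Ys\sG_Y$ is dense.

On the other hand,
$$\sG=\bigcup_{w\in W_{S_0}}w\,\sG_Yw_0\sG_Y.$$
To see this, given $g$, choose $w\in W_{S_0}$ so that $w^{-1}g\in BvB$ with $v$ as long as possible. Every element of $S_0$ then shortens $v$ on the left, so $v\in w_0W_{S-S_0}$. It follows that $\sG_Yw_0\sG_Y$ is dense too.

By (P2), $w_0\in W_YsW_Y$. So $w_0$ has a reduced expression containing $s$ once. Every element of $W_{S_0}$ is a subword of it, and hence $W=W_Y\cup W_YsW_Y$. In other words, $\sG$ is $2$-transitive on $\sX:=\sG/\sG_Y$.

We apply Lemma 2 to both Tits systems. For $(B,N)$, it shows that $S_0$ has type $A_n$ with end vertex $s$, and $n\geqslant2$ because of $t$. So $\sX$ is the point set of a $\sG$-invariant projective space $\Pi$ of dimension $n$, in which $\sG_{S-\{t\}}$ is the stabilizer of a line. For the standard system, it shows that $\bP$ belongs to an end vertex of a component of $R$ of type $A_m$, with $m\geqslant1$.

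\pp{\bf 4.3.} Suppose that $m\geqslant2$. The standard building then gives a second projective space $\Pi'$ on $\sX$. Let $\ell$ and $\ell'$ be the lines of $\Pi$ and $\Pi'$ through two points $x\neq y$. By strong transitivity, each of $\sX-\ell$ and $\sX-\ell'$ is a single orbit of the stabilizer of $(x,y)$. Hence $\ell=\ell'$ or $\sX=\ell\cup\ell'$. By $2$-transitivity, the same alternative holds for all pairs.

In the second case, take two points outside $\ell'$, and let $\ell''$ be the line of $\Pi'$ through them. Both points lie on $\ell$, so $\sX=\ell\cup\ell''$. Then $\sX-\ell\subseteq\ell'\cap\ell''$ has at most one point, which is absurd.

So $\Pi$ and $\Pi'$ have the same lines, and $\sG_{S-\{t\}}$ is a parabolic subgroup of the standard system. It contains $B$ but not $\sG_Y$, contrary to (i).

Suppose next that $m=1$, and let $x\in\sX$ be the point fixed by $\sG_Y$. The group $\sR_{us,k}(\bP)(k)$ induces on $\sX$ a nilpotent group $V$, normalized by $\sG_Y$ and simply transitive on $\sX-\{x\}$. Choose a line $\ell$ of $\Pi$ through $x$, and $v\in V$ carrying one point of $\ell-\{x\}$ to another.

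Then $v$ stabilizes $\ell$. Since $\sG_Y$ is $2$-transitive on the lines through $x$, Lemma 1 shows that $v$ stabilizes all of them. So $v$ induces a central collineation in any plane through $x$. A central collineation of a projective plane has an axis, and therefore $v$ fixes a point other than $x$. This is impossible, and (ii) is proved.

\pp{\bf 4.4. Proof of (iii).} Return to the original $\bG$, and put $\sP=\sG_Y=\sG\cap\bP(k)$. The minimal proper overgroups of $\sP$ can be listed using either Tits system. By (ii), this gives a bijection $r\mapsto s(r)$ from $R-J$ onto $S-Y$ with
$$\sP r\sP=\sP s(r)\sP,$$
and $\sP\cup\sP r\sP$ is a group. By Lemma 2, $r$ is an end vertex of a component of type $A$ of $J\cup\{r\}$. Moreover, by (ii) and 2.3:

\pp$(*)$ {\it if the word $s(r_1)\cdots s(r_l)$ is reduced, then $\sP r_1\sP\cdots\sP r_l\sP$ is a single double coset of $\sP$.}

\vskip2mm
Let $R_0$ be as in (iii), and choose adjacent vertices $r\in R_0-J$ and $u\in J$. It suffices to prove that $R_0\subseteq J\cup\{r\}$. If not, there is a path $r,u_1,\dots,u_l,r'$ of distinct vertices, with all $u_i\in J$ and $r'\notin J$.

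If $l\geqslant1$, the distinct elements $rr'$ and $ru_1\cdots u_lr'$ are each shortest in their double cosets modulo $\langle J\rangle$. Both lie in $\sP r\sP r'\sP$, contrary to $(*)$.

If $l=0$, then $rr'$ and $r'r$ represent different double cosets. So $s(r)$ and $s(r')$ do not commute, and $s(r)s(r')s(r)$ is reduced. Since $R$ is a forest, $u$ is not adjacent to $r'$. The only reduced expressions of $rr'ur$ are then $rr'ur$ and $rur'r$. Thus $rr'r$ and $rr'ur$ are distinct shortest representatives, and both lie in $\sP r\sP r'\sP r\sP$. This again contradicts $(*)$.

Finally, if $S$ is connected, then $Y=S$ or $Y=\emptyset$. In the first case $\bP=\bG$, and in the second $B=\sG\cap\bP(k)$.\hfill$\square$

\head{5. Proof of Theorem B}

\ni{\bf 5.1.} Let $\bP$, $Y$, $J$ and $\sP$ be as in \S4, and let $\sK$ be the kernel of $\sP\to\bP^{\ad}(\ok)$. The Zariski-closure of the image of $U$ in $\bP^{\ad}$ is virtually solvable, and it is normal because $B$ is dense in $\bP$. As $\bP^{\ad}$ is adjoint, this closure is trivial. So $U\subseteq\sK$. From $B=UH$ we also get $BwB=UwB$ for all $w\in W$.

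By (P1) applied to $\bP$, the group $U$ lies in every minimal pseudo-parabolic $k$-subgroup $\bP_0$ of $\bP$. For $r\in R-J$, the element $s(r)$ commutes with $Y$, so $\sP r\sP=Us(r)\sP$. Hence $\sG\cap\bP_0(k)$ is transitive on $\sP r\sP/\sP$. This means that $\langle J\rangle r\langle J\rangle=r\langle J\rangle$, so $r$ is adjacent to no vertex of $J$. Thus $J$ is a union of components of $R$.

\pp{\bf 5.2.} In particular, $\bP$ has an opposite which is a $\sG$-conjugate of $\bP$. The double cosets of $\sP$ are represented by $W_{S-Y}$. So we may take this opposite to be $n\bP n^{-1}$, where $n\in N$ represents some $w\in W_{S-Y}$. The intersection $\bM=\bP\cap n\bP n^{-1}$ is the centralizer of a cocharacter. It is isomorphic to $\bP/\sR_{us,k}(\bP)$, hence quasi-reductive, and $\bM^{\ad}=\bP^{\ad}$.

We claim that $\sK_1:=\sK\cap\bM(k)$ is nilpotent. Let $\bT$ be a maximal torus of the quasi-reductive group $\bM_{k_s}$, and $\mu$ a regular cocharacter of $\bT$. Since $\bT$ centralizes the $k_s$-unipotent radical ([15], 1.1), the groups $P_{\bM}(\pm\mu)$ are pseudo-parabolic and their intersection is $Z_{\bM}(\bT)$. By (P1) over $k_s$, both contain $\sK_1$. So $\sK_1$ lies in a Cartan subgroup, and Cartan subgroups are nilpotent.

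\pp{\bf 5.3.} Suppose that there is an $s\in Y$, and let $n_s\in N$ represent it. Write the base chamber as $(C,C')$, according to the decomposition $S=Y\sqcup(S-Y)$. Let $\mathfrak p$ be the $s$-panel of $C$ in the first factor.

The group $U$ is transitive on $BswB/B$. This set consists of the pairs $(C_1,C_1')$ with $C_1\in\mathfrak p-\{C\}$ and $C_1'$ at Weyl distance $w$ from $C'$. Therefore the stabilizer
$$U_1=U\cap n\sP n^{-1}\subseteq\sK_1$$
of $nC'$ in $U$ fixes $C$ and is transitive on $\mathfrak p-\{C\}$.

As $s$ commutes with $w$, the element $n_s$ lies in $\sP\cap n\sP n^{-1}$, and so it normalizes $\sK_1$. It stabilizes $\mathfrak p$ and moves $C$. Hence $U_1$ and $n_sU_1n_s^{-1}$ generate a nilpotent group which is $2$-transitive on $\mathfrak p$. Since $\#\mathfrak p\geqslant3$, this contradicts Lemma 1.

So $Y=\emptyset$. By Theorem A, $W$ is finite and $B=\sG\cap\bP(k)$.

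\pp{\bf 5.4.} The building of a Tits system depends only on $B$. Ours is therefore the building of the standard system of type $J$. If $(B,N)$ is saturated, $N$ is the full stabilizer of an apartment through the base chamber. A spherical building has only one system of apartments, so $(B,N)$ is standard of type $J$. The standard systems of type $J$ form one conjugacy class, and different sets $J$ give non-conjugate groups $B$. This completes the proof.\hfill$\square$

\head{6. Proof of Theorem C}

We shall construct a strongly transitive action of $\bG(k)$ by transfinite induction. A generic element satisfies no relation with the elements already treated, so its action can be prescribed at will.

\pp{\bf 6.1.} Let $k_0\subseteq k$ be a field of definition of $\bG$, and let $\bL$ be the adjoint $k_0$-form. The next lemma is a case of the results of Tomanov [20] and Gordeev [10] on identities with constants. We give the argument for completeness.

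\pp{\bf Lemma 3.} {\em If $t\in\bL(k)$ is generic over $k_0$, then $t$ has infinite order and $\langle\bL(k_0),t\rangle=\bL(k_0)*\langle t\rangle$.}

\pp{\it Proof.} Consider a word $\gamma_0t^{n_1}\gamma_1\cdots t^{n_l}\gamma_l$ with $l\geqslant1$, all $n_i\ne0$, and $\gamma_i\ne1$ for $0<i<l$. It is enough to show that it is not identically $1$ as $t$ runs through $\bL(\ok)$.

Let $\theta$ be the highest root, and $p_\pm$ the projections of $\Lie(\bL)$ onto the root spaces of $\pm\theta$. Substitute $t=g\theta^\vee(\tau)g^{-1}$ and conjugate the word by $g^{-1}$. In the adjoint representation we obtain a Laurent polynomial in $\tau$. Its coefficient of $\tau^{2\sum|n_i|}$ is
$$\gamma_0'\,p_{\epsilon_1}\gamma_1'\cdots p_{\epsilon_l}\gamma_l',\qquad\text{where }\gamma_i'=g^{-1}\gamma_ig,\quad\epsilon_i=\mathrm{sign}(n_i).$$
The $p_\pm$ have rank one and $\bL$ is irreducible. So this coefficient is nonzero for some $g$, provided every nontrivial conjugacy class meets each of the open sets $\{\gamma\mid p_\epsilon\gamma p_{\epsilon'}\neq0\}$.

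For $\epsilon=\epsilon'$, conjugate $\gamma$ into a Borel subgroup stabilizing the root space. For $\epsilon\ne\epsilon'$, by symmetry we need only treat $p_-\gamma p_+$, and we may replace the class by its closure.

The closure contains a nontrivial semi-simple element or a nontrivial root element. Indeed, it contains the semi-simple part of $\gamma$. If $\gamma$ is unipotent, write a conjugate as a product of positive root elements, and use a cocharacter to contract all factors except one belonging to an extremal root of the support.

All roots are conjugate, as $\bL$ is simply laced. So the closure contains an element $hx_{-\theta}(c)$ with $c\ne0$ and $h$ in the maximal torus. (In the semi-simple case, arrange that $\theta(h)\neq1$ and conjugate by $x_{-\theta}(1)$.) For this element $p_-\gamma p_+\neq0$.\hfill$\square$

\pp{\bf 6.2.} Fix an irreducible finite Coxeter system other than $H_3$ and $H_4$. For a group $\Lambda$, we define {\it $\Lambda$-buildings} of this type and their {\it extensions}.

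If the type is crystallographic, let $\bE$ be a split adjoint group with this Weyl group over $F=\overline{\mathbf{Q}}$. A $\Lambda$-building is given by a field $K\supseteq F$, an action $\sigma$ of $\Lambda$ on $K$ over $F$, and a cocycle
$$c:\Lambda\to\bE(K),\qquad c_{\gamma\delta}=c_\gamma\,\sigma_\gamma(c_\delta).$$
The element $\gamma$ acts on the building of $\bE(K)$ by the type-preserving automorphism $c_\gamma\circ\sigma_\gamma$. An extension, possibly to a larger group, is a field extension together with extensions of $\sigma$ and $c$.

Otherwise the type is $I_2(m)$ with $m\geqslant5$. A $\Lambda$-building is then a thick generalized $m$-gon, regarded as a bipartite graph, with a type-preserving action of $\Lambda$. An extension is an equivariant inclusion of graphs.

A {\it frame} is an apartment together with one of its chambers. In both cases the union of a chain of extensions is again a building of the same kind, and each of its frames comes from a member of the chain.

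\pp{\bf Lemma 4.} {\em Let $\Delta$ be a $\Lambda$-building.
\begin{enumerate}
\item[(a)] For every group $\Lambda'\supseteq\Lambda$, it extends to a $\Lambda'$-building.
\item[(b)] Given two frames of $\Delta$, it extends to a $(\Lambda*\langle t\rangle)$-building, with $\langle t\rangle$ infinite cyclic, in which $t$ carries the first frame to the second.
\end{enumerate}
If the given data have cardinality at most an infinite cardinal $\kappa$, so do the extensions.}

\pp{\it Proof.} Consider first the crystallographic case. For (b), let $t$ act trivially on $K$, and let $c_t\in\bE(K)$ carry the first frame to the second. This defines a homomorphism $\Lambda*\langle t\rangle\to\bE(K)\rtimes\mathrm{Aut}(K/F)$, as required.

For (a), let $K_1$ be the function field of $\bE_K$ and $y\in\bE(K_1)$ the generic point. Extend $\sigma$ to $K_1$ by $\sigma_\gamma(y)=yc_\gamma$. The cocycle identity says that this is an action of $\Lambda$.

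Now form the tensor product over $F$ of copies of $K_1$ indexed by $\Lambda'/\Lambda$. It is a domain, since $F$ is algebraically closed. Choose coset representatives $r_i$, with $r_0=1$. If $\gamma r_i=r_j\delta$ with $\delta\in\Lambda$, let $\gamma\in\Lambda'$ map the $i$-th copy to the $j$-th by $\sigma_\delta$. This gives an action $\sigma'$ of $\Lambda'$ on the fraction field $K'$, extending the action of $\Lambda$ on the copy $K_1$ of index $0$. The cocycle $c'_\gamma=y^{-1}\sigma'_\gamma(y)$ extends $c$.

For polygons we use the free construction of Tits [19]; see also [21], \S1.3. Start with a bipartite graph of girth at least $2m$ containing a cycle of length $2m+2$. Make it connected by joining a new vertex to each old one by a new path, of length $2m$ or $2m+1$ according to type. Then join every pair at distance $m+1$ by a new path of length $m-1$, and repeat this step countably often. The result is a thick generalized $m$-gon. The construction is canonical, so type-preserving group actions extend to it. A thick $m$-gon contains a cycle of length $2m+2$, so for (a) we may apply the construction to the disjoint union $\Lambda'\times_\Lambda\Delta$.

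For (b), let $\varphi:\Sigma\to\Sigma'$ be the type-preserving isomorphism between the two frames, and put $\Lambda'=\Lambda*\langle t\rangle$. In $\Lambda'\times_\Lambda\Delta$, identify $\gamma t\cdot x$ with $\gamma\cdot\varphi(x)$ for all $\gamma\in\Lambda'$ and $x\in\Sigma$. The copies of $\Delta$ are thereby glued along $2m$-cycles in the pattern of the Bass--Serre tree. So $\Delta$ embeds in the result, and $t$ acts as required.

The girth remains at least $2m$. By induction over finite subtrees, it suffices to check this for two graphs of girth at least $2m$ glued along a $2m$-cycle $\Sigma$. A cycle contained in neither graph has, in each of them, an arc meeting $\Sigma$ only in its ends. These ends are at distance at most $m$ in $\Sigma$, so each arc has length at least $m$. We may thus apply the free construction.\hfill$\square$

\vskip2mm
For a reducible Coxeter system without $H_3$ and $H_4$, we define $\Lambda$-buildings as products over the components. Lemma 4 then holds factor by factor.

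\pp{\bf 6.3.} Fix such a Coxeter system. Let $\kappa$ be the transcendence degree of $k$, so that $\#k=\kappa$, and enumerate $k=\{x_\xi\mid\xi<\kappa\}$. Let $k_0$ be a finitely generated field of definition of $\bG$.

We construct increasing subfields $k_\xi$ of transcendence degree less than $\kappa$, and a chain of $\Lambda_\xi$-buildings $\Delta_\xi$ of cardinality at most $\kappa$, where $\Lambda_\xi$ is the image of $\bG(k_\xi)$ in $\bL(k)$. Let $\Delta_0$ be a countable building of our class with trivial action, and fix a frame $f$ in it. At limit ordinals we take unions.

At step $\xi$ we are given a frame $f_\xi$ of $\Delta_\xi$, chosen as explained below. The group $\bG$ is unirational over $k_\xi$ ([3], 18.2), and $k$ has infinite transcendence degree over $k_\xi$. So there is a point $t_\xi\in\bG(k)$ generic over $k_\xi$. Put $k_{\xi+1}=k_\xi(t_\xi,x_\xi)$.

By Lemma 3, $\Lambda_\xi$ and the image of $t_\xi$ generate their free product inside $\Lambda_{\xi+1}$. Lemma 4(b), followed by Lemma 4(a), gives a $\Lambda_{\xi+1}$-building $\Delta_{\xi+1}$ extending $\Delta_\xi$ in which
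$$t_\xi f=f_\xi.$$

To choose the $f_\xi$, fix in advance a map $\kappa\to\kappa\times\kappa$ all of whose fibers are unbounded. When $\Delta_\alpha$ is constructed, list its frames by $\kappa$, allowing repetitions. If $\xi$ maps to $(\alpha,\beta)$ with $\alpha\leqslant\xi$, let $f_\xi$ be the $\beta$-th frame of $\Delta_\alpha$. Otherwise let $f_\xi=f$. Then every frame of $\Delta=\bigcup\Delta_\xi$ equals $f_\xi$ for unboundedly many $\xi$.

Since $k=\bigcup k_\xi$, the group $\bG(k)$ acts on the thick building $\Delta$, and it is transitive on frames. The stabilizers $B$ and $N$ of the chamber and the apartment of $f$ therefore form a Tits system with the prescribed Coxeter system ([1], Ch.\,6).

Finally, $B$ contains $t_\xi$ for unboundedly many $\xi$. A nonzero regular function on $\bG$ is defined over some $k_\alpha$, and does not vanish at $t_\xi$ for $\xi\geqslant\alpha$. So $B$ is Zariski-dense.\hfill$\square$

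\pp{\it Remark 3.} By Theorem B, none of these systems of positive rank is weakly-split, even with $U$ virtually solvable. For a crystallographic type, $\Delta$ is nevertheless the building of a split semi-simple group over a field of characteristic zero, whatever the characteristic of $k$. So the splitting hypothesis in Theorem B cannot be replaced by the Moufang property of the building.

\head{References}

{\parindent0pt\parskip1mm
1. P.\,Abramenko, K.\,S.\,Brown, {\it Buildings: Theory and Applications}, Graduate Texts in Mathematics 248, Springer (2008).

2. P.\,Abramenko, M.\,Zaremsky, {\it Some reductive anisotropic groups that admit no non-trivial split spherical $BN$-pairs}, arXiv:1108.4913.

3. A.\,Borel, {\it Linear Algebraic Groups}, 2nd edition, Springer (1991).

4. A.\,Borel, J.\,Tits, {\it \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent.\,Math. {\bf 12} (1971), 95--104.

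5. N.\,Bourbaki, {\it Lie Groups and Lie Algebras}, Chapters 4--6, Springer (2002).

6. J.\,Brundan, {\it Double coset density in classical algebraic groups}, Trans.\,Amer.\,Math.\,Soc. {\bf 352} (2000), 1405--1436.

7. P.-E.\,Caprace, T.\,Marquis, {\it Can an anisotropic reductive group admit a Tits system?}, Pure Appl.\,Math.\,Q. {\bf 7} (2011), 539--557.

8. B.\,Conrad, O.\,Gabber, G.\,Prasad, {\it Pseudo-reductive Groups}, 2nd edition, Cambridge University Press (2015).

9. T.\,De Medts, F.\,Haot, K.\,Tent, H.\,Van Maldeghem, {\it Split $BN$-pairs of rank at least $2$ and the uniqueness of splittings}, J.\,Group Theory {\bf 8} (2005), 1--10.

10. N.\,L.\,Gordeev, {\it Freedom in conjugacy classes of simple algebraic groups and identities with constants}, Algebra i Analiz {\bf 9} (1997), no.\,4, 63--78.

11. R.\,Guralnick, G.\,Malle, P.\,H.\,Tiep, {\it Products of conjugacy classes in finite and algebraic simple groups}, Adv.\,Math. {\bf 234} (2013), 618--652.

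12. G.\,Kempf, {\it Instability in invariant theory}, Ann.\,of Math. {\bf 108} (1978), 299--316.

13. B.\,Leeb, C.\,Ramos-Cuevas, {\it The center conjecture for spherical buildings of types $F_4$ and $E_6$}, Geom.\,Funct.\,Anal. {\bf 21} (2011), 525--559.

14. B.\,M\"uhlherr, J.\,Tits, {\it The center conjecture for non-exceptional buildings}, J.\,Algebra {\bf 300} (2006), 687--706.

15. G.\,Prasad, {\it Weakly-split spherical Tits systems in quasi-reductive groups}, Amer.\,J.\,Math. {\bf 136} (2014), 807--832; arXiv:1103.5970.

16. C.\,Ramos-Cuevas, {\it The center conjecture for thick spherical buildings}, Geom.\,Dedicata {\bf 166} (2013), 349--407.

17. D.\,Speyer, {\it Powers of Coxeter elements in infinite groups are reduced}, Proc.\,Amer.\,Math.\,Soc. {\bf 137} (2009), 1295--1302.

18. J.\,Tits, {\it Buildings of Spherical Type and Finite $BN$-pairs}, Lecture Notes in Mathematics 386, Springer (1974).

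19. J.\,Tits, {\it Endliche Spiegelungsgruppen, die als Weylgruppen auftreten}, Invent.\,Math. {\bf 43} (1977), 283--295.

20. G.\,M.\,Tomanov, {\it Generalized group identities in linear groups}, Math.\,USSR-Sb. {\bf 51} (1985), 33--46.

21. H.\,Van Maldeghem, {\it Generalized Polygons}, Birkh\"auser (1998).
}

\end{document}
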